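\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\Cl}{\mathcal C}
\newcommand{\tG}{\widetilde G}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\mathfrak p}
\newcommand{\ii}{\mathbf i}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\dahc}{\ddot{\mathcal H}^{\mathfrak c}}

\begin{document}

\title[Spin Hecke algebras of orbifolds]
{Spin Hecke algebras of orbifolds, geodesic bases, and the symmetrizing trace conjecture}
\author{Claude}
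\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach Hecke algebras to central extensions of discrete groups
acting on simply connected manifolds of nonpositive curvature, and we
prove a PBW theorem for them over the integers. The basis consists of
geodesics, and the only obstruction lies in codimension three. One
application is the construction of the elliptic double affine
Hecke-Clifford algebra, which degenerates to Wang's trigonometric
algebra. Another is the freeness of the Hecke algebras of all complex
crystallographic and complex hyperbolic groups. Finally, we prove the
symmetrizing trace conjecture of Brou\'e, Malle and Michel for all
finite complex reflection groups, without using their classification.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Cherednik's double affine Hecke algebras (DaHa) come in a rational, a
trigonometric and an elliptic version \cite{Ch}. Wang \cite{W} found
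analogues of the first two for the spin symmetric group, by way of the
double affine Hecke-Clifford algebras (DaHCa). He proposed to look for
a setting in which spin Hecke algebras can be defined in general; see
\cite{KW} for the classical Weyl groups. The obstacle is that the
groups involved are not Coxeter groups, so reduced words are not
available to produce a basis.

The same obstacle arises in the absence of spin.
Brou\'e-Malle-Rouquier \cite{BMR} attached a Hecke algebra to every
finite complex reflection group, and Etingof \cite{E1} to every complex
orbifold. For orbifolds with contractible universal cover these
algebras are flat over formal power series. Finding a basis over the
ring of polynomial parameters has been much harder. For finite groups
this is the BMR freeness conjecture, settled case by case over twenty
years and partly by computer (see \cite{E2, Ts} and the references
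therein). For the generalized DaHa's of Etingof-Gan-Oblomkov it was
left open in \cite{EGO}; the case of rank one is in \cite{EOR}.
Brou\'e-Malle-Michel \cite{BMM} conjectured further that the Hecke
algebra of a finite complex reflection group has a canonical
symmetrizing trace. Such traces have been found for the Coxeter
groups, for the infinite series, and for some of the exceptional
groups (cf. \cite{MM, MaMi, BCCK}).

In this paper we show that geodesics can take the place of reduced
words in all of these problems.

\subsection{}
Let $G$ be a discrete group of isometries of a complete simply
connected manifold of nonpositive curvature. In Section~\ref{sec:def}
we define a Hecke algebra $\HH$ over a ring $R$, starting from a
central extension of $G$ and a family of fixed loci of codimension
two. No complex structure is needed, and $G$ may reverse orientation.
Let $b_g$ be the geodesic from $x$ to $gy$, for two generic points
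$x,y$. Our PBW Theorem~\ref{th:PBW} states that the $b_g$ always span
$\HH$. When the parameters deform those of the twisted group algebra,
it states that
$$\HH \cong \bigoplus_{g\in G} R\, b_g$$
if and only if the same holds for certain finite subgroups of $SO(3)$,
attached to the strata of codimension three. The two assertions are
proved in Sections~\ref{sec:span} and \ref{sec:indep}.

A holomorphic action has no such strata. Thus the Hecke algebras of
all complex crystallographic and complex hyperbolic groups are free
over their integral parameter rings. For finite groups we obtain a
uniform proof of the BMR freeness theorem.

In Section~\ref{sec:clifford} we take $G=\Gamma^n\rtimes S_n$, where
$\Gamma$ is a discrete group of isometries of the Euclidean or
hyperbolic plane. If $\Gamma$ reverses orientation, then the Hecke
relation forces a spin cover of $G$, and with this cover the PBW
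property holds. When $\Gamma$ is generated by two parallel reflections
and a translation along their mirrors, the result is the elliptic
DaHCa $\dahc$. We give a short presentation of it, establish the
triangular decomposition
$$\dahc\cong \Z[X_1^{\pm1},\ldots,X_n^{\pm1}]\otimes \HH^{\mathfrak c}_n
\otimes \Z[Y_1^{\pm1},\ldots,Y_n^{\pm1}],$$
where $\HH^{\mathfrak c}_n$ is Olshanski's Hecke-Clifford algebra
\cite{Ol}, and show that it degenerates to Wang's trigonometric DaHCa.

In Section~\ref{sec:trace} we prove the conjecture of
Brou\'e-Malle-Michel for every finite complex reflection group
(Theorem~\ref{th:trace}). The trace is the coefficient of the longest
geodesic. The same theorem contains the lifting conjecture of
Malle-Michel \cite{MaMi}, and the freeness and trace conjectures for
parabolic subalgebras studied by Chavli-Chlouveraki \cite{CC}.

\subsection{}
The shortening of curves by local replacement goes back to Birkhoff.
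Straight paths occur in Grinberg's Picard-Lefschetz theory for polar
representations \cite{Gr}, and geodesics were used by Allcock-Basak
\cite{AB} to generate braid-like groups. Closest to our point of view
is the work of Honda, Krutowski, Tian and Yuan \cite{HTY, HKTY}, who
relate completed Hecke algebras of surfaces to Floer theory and to the
Morse theory of path spaces. Section~\ref{sec:indep} extends to real
and twisted actions the formal flatness theorem of \cite{E1}. The
principle that the obstructions come from rank three is due to
Etingof-Rains \cite{ER}, for the even subgroups of Coxeter groups.
The main new ingredient here is Theorem~\ref{th:straight}, which
straightens any braid into a \emph{finite} sum without increasing its
length.

\section{The Hecke algebras of orbifolds}\label{sec:def}

\subsection{The braids}
Let $E$ be a complete simply connected Riemannian manifold of
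nonpositive curvature, with distance $d$. Any two points $x,y$ are
joined by a unique geodesic $[x,y]$, and every geodesic minimizes
length. Normal coordinates at a point $p$ are global, and the
isometries fixing $p$ are linear in these coordinates.

Let $G$ be a discrete group of isometries of $E$. An \emph{axis} is a
submanifold $H$ of codimension two which is the fixed point set of an
element of $G$. The rotations about $H$ in $G$ form a cyclic group, of
order $m_H\ge 2$. Fix a $G$-stable set $\A$ of axes. It is locally
finite. Put $E^\circ=E\setminus\bigcup_{H\in\A}H$. Fix also a
commutative ring $R$, a subgroup $K\subset R^\times$, and a central
extension
$$1\longrightarrow K\longrightarrow\tG\longrightarrow G\longrightarrow1.$$

For $x,y\in E^\circ$, a \emph{braid} from $x$ to $y$ is a pair
$b=(\gamma,g)$, where $g\in\tG$ and $\gamma$ is a piecewise smooth path
in $E^\circ$ from $x$ to $gy$. We identify a path $\gamma$ with
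$(\gamma,1)$. The \emph{length} $\ell(b)$ is the length of $\gamma$,
and the \emph{excess} of $b$ is $\ell(b)-d(x,gy)$. Braids are composed
by
$$(\gamma,g)(\gamma',g')=(\gamma\cdot g\gamma',\,gg'),$$
with paths read from left to right. Their homotopy classes form a
groupoid $B(x,y)$. The group $B=B(x,x)$ is an extension of $\tG$ by
$\pi_1(E^\circ,x)$.

Consider a triple $\nu=(H,o,s)$, where $H\in\A$, $o$ is an orientation
of the normal bundle of $H$, and $s\in\tG$ lifts the rotation about $H$
through $2\pi/m_H$ in the direction $o$. Let $z\in E^\circ$ be close to
a point of $H$ which lies on no other axis, and let $\gamma$ be the
small arc from $z$ to $sz$ in the direction $o$. A \emph{meridian} of
type $\nu$ is a conjugate of $(\gamma,s)$ by a path.

\subsection{The Hecke algebra}
A \emph{Hecke datum} assigns to each triple $\nu=(H,o,s)$ a monic
polynomial $P_\nu\in R[t]$ of degree $m=m_H$ with invertible constant
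term, in such a way that
\begin{enumerate}
\item[(a)] $P_{(gH,go,gsg^{-1})}=P_\nu$ for $g\in\tG$;
\item[(b)] $P_{(H,o,cs)}(ct)=c^mP_\nu(t)$ for $c\in K$;
\item[(c)] $P_{(H,-o,s^{-1})}(t)$ is a unit multiple of
$t^mP_\nu(t^{-1})$.
\end{enumerate}

\begin{definition}
Let $\HH(x,y)$ be the $R$-module generated by $B(x,y)$, subject to the
relations
$$(\gamma,cg)=c\,(\gamma,g)\quad(c\in K),\qquad b\,P_\nu(T)\,b'=0,$$
where $T$ is a meridian of type $\nu$ and $b,b'$ are braids. These
modules form an $R$-linear category. The \emph{Hecke algebra} is
$\HH=\HH(x,x)$.
\end{definition}

Multiplication by a path from $x$ to $y$ identifies $\HH$ with
$\HH(x,y)$. We call the datum a \emph{deformation} if $R$ is a
Noetherian domain with a prime ideal $\p$, of residue characteristic
zero, such that $P_{(H,o,s)}\equiv t^{m_H}-s^{m_H}$ modulo $\p$ for all
triples. Note here that $s^{m_H}\in K$.

\subsection{The local algebras}
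For $p\in E$, let $\A_p$ be the set of axes in $\A$ through $p$, and let
$G_p$ be the finite group generated by the rotations about them.
Replacing $(G,\A)$ by $(G_p,\A_p)$, and restricting the extension and
the datum, we obtain modules $\HH_p(x,y)$ and an algebra $\HH_p$.

\begin{lemma}\label{lem:local}
Let $U$ be a $G_p$-stable open set, star-shaped about $p$, which meets
no axis in $\A\setminus\A_p$. For $x,y\in U\cap E^\circ$ there are
linear maps $\HH_p(x,y)\to\HH(x,y)$, compatible with composition, which
send each braid contained in $U$ to itself.
\end{lemma}

\begin{proof}
Radial contraction towards $p$ commutes with $G_p$, preserves $U$ and
the complement of the axes in $\A_p$, and moves any compact set into
$U$. Hence the braids, homotopies and meridians which define
$\HH_p(x,y)$ may all be taken in $U$.
\end{proof}

\subsection{The PBW theorem}
Call a pair $x,y\in E^\circ$ \emph{generic} if no segment $[x,gy]$ meets
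an axis in $\A$. For fixed $x$ this excludes a set of $y$ of measure
zero. Choose a lift $\tilde g\in\tG$ of each $g\in G$, and put
$b_g=([x,gy],\tilde g)$.

\begin{theorem}\label{th:PBW}
Let $(x,y)$ be generic.
\begin{enumerate}
\item Every braid $b$ from $x$ to $y$ is an $R$-linear combination in
$\HH(x,y)$ of those $b_g$ for which $d(x,gy)\le\ell(b)$.
\item Assume that the datum is a deformation. Then $\{b_g\}_{g\in G}$ is
a basis of $\HH(x,y)$ if and only if $\HH_p$ is free of rank $|G_p|$ for
every $p$ such that $\bigcap_{H\in\A_p}H$ has codimension three.
\end{enumerate}
\end{theorem}

The proof occupies the next two sections.

\begin{corollary}\label{cor:complex}
Suppose that $E$ is K\"ahler, that $G$ acts holomorphically, and that
$\tG=G$. Let $R=\Z[u_{H,k}^{\pm1}]$, with $m_H$ indeterminates for each
$G$-orbit in $\A$, and assign the polynomial $\prod_k(t-u_{H,k})$ to the
positive meridians of $H$. Then $\HH$ is a free $R$-module with a basis
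of braids indexed by $G$.
\end{corollary}

\begin{proof}
The group preserves the complex orientations of the normal bundles, so
these polynomials extend by (c) to a Hecke datum. Sending the
$u_{H,k}$ to the $m_H$-th roots of unity shows that it is a deformation.
Every intersection of axes has even codimension.
\end{proof}

\section{The straightening of braids}\label{sec:span}

Call a braid $b$ \emph{straightenable} if, for every $\eta>0$, it is
equal in $\HH(x,y)$ to a linear combination of braids of excess less
than $\eta$ and of length less than $\ell(b)+\eta$. The endpoints need
not be generic. If $\A$ is empty, then every braid is straightenable,
since $E$ is simply connected.

\subsection{The passage from local to global}

\begin{lemma}\label{lem:global}
Let $b$ be a braid from $x$ to $y$. Suppose that all braids for
$(G_p,\A_p)$ are straightenable whenever $d(x,p)+d(p,Gy)\le\ell(b)$.
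Then $b$ is straightenable.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Call a braid from $x$ to $y$ \emph{bad} if it does not lie
in the span of the braids of excess less than $\eta$ and length less
than $\ell(b)+\eta$. Suppose that $b$ is bad, and let $L\le\ell(b)$ be
the infimum of the lengths of the bad braids. A bad braid of length
less than $\ell(b)+\eta$ has excess at least $\eta$. In particular
$L>0$.

Parametrize all braids by $[0,L]$, with constant speed. Let
$\mathcal S$ be the set of uniform limits of sequences of bad braids
whose lengths tend to $L$. By the Arzel\`a-Ascoli theorem and a diagonal
argument, $\mathcal S$ is a nonempty compact set of $1$-Lipschitz paths
in $E$ from $x$ to $Gy$. Hence we can choose $c\in\mathcal S$ and
$t\in[0,L]$ such that
\begin{equation}\label{eq:max}
d(x,c(t))=t,\qquad\text{with $t$ as large as possible.}
\end{equation}
Let $b_k=(\gamma_k,g_k)$ be bad braids which converge to $c$, with
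$\ell(b_k)\to L$. If $t=L$, then their excesses tend to zero, which is
impossible. So $t<L$.

The point $p=c(t)$ satisfies $d(x,p)+d(p,Gy)\le L$. Choose $h>0$ such
that $t+h\le L$ and the ball $U$ of radius $4h$ about $p$ meets no axis
in $\A\setminus\A_p$. Put $t_0=\max(t-h,0)$ and $t_1=t+h$. Straighten
the path $\gamma_k|_{[t_0,t_1]}$ for $(G_p,\A_p)$, with accuracy $1/k$.
For large $k$ all the resulting braids $(\beta,w)$ lie in $U$. By
Lemma~\ref{lem:local}, $b_k$ is a linear combination of the braids
$$\gamma_k|_{[0,t_0]}\cdot(\beta,w)\cdot(\gamma_k|_{[t_1,L]},g_k).$$
At least one of these is bad. Denote it by $b_k'$, and its middle
factor by $(\beta_k,w_k)$. Then $L\le\ell(b'_k)<\ell(b_k)+1/k$.
Therefore $\ell(\beta_k)\to t_1-t_0$, while the excess of $\beta_k$
tends to zero.

After passing to a subsequence, the image $w\in G_p$ of $w_k$ is
constant, and the $b_k'$ converge to some $c'\in\mathcal S$. We have
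$$c'(t_0)=c(t_0),\qquad c'(t_1)=w\,c(t_1),\qquad
d(c'(t_0),c'(t_1))=t_1-t_0.$$
Since $w$ fixes $p$, we also have $d(p,c'(t_1))=d(p,c(t_1))\le h$,
while $d(c(t_0),p)=t-t_0$. Thus $p$ lies on $[c(t_0),c'(t_1)]$. If
$t>0$, this segment overlaps $[x,p]$ in a segment of positive length,
so their union is a geodesic. If $t=0$, it starts at $x$. In both cases
$d(x,c'(t_1))=t_1$, contrary to \eqref{eq:max}.
\end{proof}

\subsection{The case of one axis}
The Hecke relation enters through the following lemma.

\begin{lemma}\label{lem:one}
If $\A=\{H\}$ and $G$ consists of the rotations about $H$, then every
braid is straightenable.
\end{lemma}

\begin{proof}
Given $x$ and $y$, choose $p\in H$ for which $D=d(x,p)+d(p,y)$ is
minimal. Braids of length less than $D$ are straightenable by
Lemma~\ref{lem:global}, because the points occurring in its hypothesis
lie off $H$.

In normal coordinates at $p$, the axis is a linear subspace. Up to
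homotopy and a factor in $K$, a braid from $x$ to $y$ is determined by
the total angle $\varphi$ through which it turns about $H$. These angles
form a coset of $(2\pi/m_H)\Z$. Since the Hecke polynomial is monic
with invertible constant term, any $m_H$ consecutive angles give a
spanning set of $\HH(x,y)$. We use those in $(-\pi,\pi]$.

Let $\varphi$ be such an angle, and let $gy$ be the corresponding
endpoint. The broken geodesic $[x,p]\cup[p,gy]$ has length $D$ and meets
$H$ only at $p$. If $|\varphi|<\pi$, cut off its corner by a short
straight chord in the normal coordinates. This gives a braid of angle
$\varphi$ and of length less than $D$, which is straightenable.

Suppose that $\varphi=\pi$. By the choice of $p$, the unit vectors at
$p$ pointing to $x$ and to $gy$ have opposite components along $H$.
Their normal components then have equal lengths, and they point in
opposite directions. So the broken geodesic is $[x,gy]$. A small detour
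around $H$ gives a braid of angle $\pi$ whose length is arbitrarily
close to $d(x,gy)=D$.

Thus, for every $\eta>0$, the module $\HH(x,y)$ is spanned by braids of
excess less than $\eta$ and length less than $D+\eta$. This takes care
of the braids of length at least $D$.
\end{proof}

\subsection{The case of a finite group}

\begin{lemma}\label{lem:finite}
If the axes in $\A$ have a common point, and $G$ is generated by the
rotations about them, then every braid is straightenable.
\end{lemma}

\begin{proof}
We use induction on $|\A|$, and may assume $|\A|\ge2$ by
Lemma~\ref{lem:one}. The intersection $Z$ of the axes is fixed by $G$
and has codimension at least three. Fix $x\in E^\circ$, and set
$$D(z)=\min_{p\in Z}\bigl(d(x,p)+d(p,z)\bigr),\qquad
f(z)=D(z)-\max_{g\in G}d(x,gz).$$
The function $D$ is $G$-invariant and $1$-Lipschitz. We have
$|\A_p|<|\A|$ for $p\notin Z$. So Lemma~\ref{lem:global} and the
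induction hypothesis show that
\begin{equation}\label{eq:short}
\text{a braid from $x$ to $z$ of length less than $D(z)$ is
straightenable.}
\end{equation}
The function $f$ is continuous and nonnegative, and it vanishes at $z$
only if some segment $[x,gz]$ meets $Z$. Its zero set therefore lies in
finitely many smooth images of $Z\times\mathbb R$, a manifold of
dimension at most $\dim E-2$.

It suffices to straighten a path $\gamma$ starting at $x$. Fix
$\eta>0$. By transversality, $\gamma$ is homotopic to a path
$\alpha\beta\alpha'$ of length less than $\ell(\gamma)+\eta$, where
$\alpha$ and $\alpha'$ are geodesics of length less than $\eta$, and
$f>0$ along $\beta$. Choose $\kappa>0$ with $f\ge4\kappa$ along $\beta$,
and cut $\beta$ into pieces of length less than $\kappa$.

We add these pieces to $\alpha$ one at a time. Suppose that the path
obtained so far is straightenable and ends at $z$, and let $\sigma$ be
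the next piece, from $z$ to $z'$. If $b$ is any braid from $x$ to $z$ of
excess less than $\kappa$, then
$$\ell(b\sigma)<D(z)-4\kappa+2\kappa<D(z').$$
So $b\sigma$ is straightenable by \eqref{eq:short}. It follows that the
extended path is straightenable.

Hence $\alpha\beta$ is straightenable. Appending $\alpha'$, we find that
$\gamma$ is a linear combination of braids of excess less than $3\eta$
and length less than $\ell(\gamma)+2\eta$. Since $\eta$ is arbitrary,
the lemma follows.
\end{proof}

Lemma~\ref{lem:finite} applies to every pair $(G_p,\A_p)$. Together
with Lemma~\ref{lem:global}, it gives the following.

\begin{theorem}\label{th:straight}
For any $G$, any $\A$ and any Hecke datum, every braid is
straightenable.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:PBW}~(1)]
Only finitely many $g$ satisfy $d(x,gy)<\ell(b)+1$. Each of the
corresponding segments $[x,gy]$ has a convex neighborhood in $E^\circ$.
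For small $\eta$, a path from $x$ to $gy$ of excess less than $\eta$
stays in this neighborhood, and so is homotopic to the segment. For
small $\eta$, the inequality $d(x,gy)<\ell(b)+\eta$ also implies
$d(x,gy)\le\ell(b)$. Now apply Theorem~\ref{th:straight}.
\end{proof}

\section{The linear independence of geodesics}\label{sec:indep}

We prove Theorem~\ref{th:PBW}~(2). If the $b_g$ form a basis, then $\HH$
is $R$-free. In that case any braids with distinct images in $G$ are
linearly independent, since they become so in the twisted group algebra
over the residue field of $\p$. Applying this to the geodesics which
span $\HH_p$, through Lemma~\ref{lem:local}, we see that the condition
in codimension three is necessary. We now assume that it holds.

\subsection{The lifting of modules}
We may replace $R$ by its localization at $\p$. Put $R_j=R/\p^j$.

\begin{lemma}\label{lem:lift}
Let $\Lambda$ be an $R$-algebra, free of finite rank, such that
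$\Lambda/\p\Lambda$ is semisimple. Then a $\Lambda$-module $M$ which is
free over $R_j$ lifts to a $\Lambda$-module which is free over
$R_{j+1}$. Any two lifts are isomorphic by a map inducing the identity
of $M$.
\end{lemma}

\begin{proof}
By lifting idempotents we find a projective
$\Lambda/\p^{j+1}\Lambda$-module $P$ with $P/\p P\cong M/\p M$. This
isomorphism lifts to a map $P/\p^jP\to M$, which lifts in turn to a map
from $P$ to any given lift of $M$. Both are maps of free modules over
an Artinian local ring which are bijective modulo $\p$. So both are
isomorphisms.
\end{proof}

\subsection{The deformation of the regular module}
Let $M_1$ be the group algebra of $G$ over $R_1$, twisted by the
extension $\tG$. It is a left $\HH$-module through $B\to\tG$.

\begin{proposition}\label{prop:deform}
For every $j\ge1$, the module $M_1$ lifts to an $\HH$-module $M_j$ which
is free over $R_j$.
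\end{proposition}

\begin{proof}
Given $M_j$, let $M_{j+1}$ be a free $R_{j+1}$-module lifting it. The
homomorphism $\operatorname{Aut}M_{j+1}\to\operatorname{Aut}M_j$ is
onto, with abelian kernel
$$A=\operatorname{Hom}_{R_1}(M_1,M_1\otimes\p^j/\p^{j+1}).$$
Pulling it back gives an extension $1\to A\to\widehat B\to B\to1$. The
action of $B$ on $A$ factors through $G$. As $M_1$ is the regular
module, $A$ is coinduced from the trivial subgroup, and so
$H^2(G,A)=0$. We lift $K$ to $\widehat B$ by scalars.

Let $T\in B$ be a meridian of type $\nu=(H,o,s)$, and put $m=m_H$. Call
a lift $\widehat T$ \emph{good} if $P_\nu(\widehat T)=0$. By
Lemma~\ref{lem:lift} for $R[t]/(P_\nu)$, good lifts exist and are
conjugate under $A$. The element $\mu=s^{-m}T^m$ of
$N=\pi_1(E^\circ,x)$ is a loop going once around $H$. Since it acts
trivially on $A$, its lift $\hat\mu=s^{-m}\widehat T^m$ does not depend
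on the good lift chosen. By the axioms (a)--(c), $\hat\mu$ does not
depend on $s$, and the formation of $\hat\mu$ commutes with inversion
and with conjugation by $\widehat B$.

We claim that $\mu\mapsto\hat\mu$ extends to a homomorphism
$N\to\widehat B$. Span a given loop by a disc in $E$ which is in general
position with respect to the axes. Join the base point to the
intersection points by disjoint arcs in the disc. This expresses the
loop as a product $\mu_1\cdots\mu_r$, and we send it to
$\hat\mu_1\cdots\hat\mu_r$. Different systems of arcs are related by
moves $(\mu,\mu')\mapsto(\mu\mu'\mu^{-1},\mu)$, which do not change this
product.

Since $E$ is contractible, any two discs are related by a homotopy in
general position, relative to the boundary. Such a homotopy misses the
intersections of axes of codimension at least four. Apart from
isotopies of the intersection points, it involves finitely many events
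of two kinds. In the first, two intersection points of opposite sign
appear or disappear. This inserts or deletes $\hat\mu\hat\mu^{-1}$. In
the second, the disc passes through a point $p$ of a stratum of
codimension three. This replaces a product of loops around axes near
$p$ by another such product, with the same class in the braid group of
$(G_p,\A_p)$. By Lemmas~\ref{lem:local} and \ref{lem:lift}, the action of
$\HH_p$ on $M_j$ lifts to $M_{j+1}$. In this lifted action all local
meridians are good, so each local loop $\mu$ acts by $\hat\mu$. The two
products of lifts therefore agree. This proves the claim.

We have now lifted the kernel $N\times K$ of $B\to G$ to a normal
subgroup of $\widehat B$. The quotient is an extension of $G$ by $A$,
and it splits. We obtain a splitting $\sigma:B\to\widehat B$ which
extends our lift of $N\times K$.

For a meridian $T$, write $\sigma(T)=a\widehat T$ with $a\in A$ and
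$\widehat T$ good. Since $\sigma(T)^m=\widehat T^m$, the element $a$ has
norm zero for the action of $\Z/m\Z$ generated by $T$. As $A$ is a
rational vector space, $a$ is a coboundary. So $\sigma(T)$ is conjugate
to $\widehat T$, and is good. Thus $\sigma$ makes $M_{j+1}$ an
$\HH$-module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:PBW}~(2)]
Regard the $b_g$ as elements of $B$ by means of a path from $y$ to $x$,
and suppose that $\sum_gr_gb_g=0$ in $\HH$. Let $v\in M_j$ lift
$1\in M_1$. The vectors $b_gv$ lift a basis of $M_1$, so they form an
$R_j$-basis of $M_j$. Hence $r_g\in\p^j$ for all $j$, and $r_g=0$ by
Krull's intersection theorem.
\end{proof}

\section{The elliptic double affine Hecke-Clifford algebra}
\label{sec:clifford}

\subsection{The Hecke-Clifford algebra of a plane group}
Let $\Gamma$ be a discrete group of isometries of the oriented Euclidean
or hyperbolic plane $\Pi$. Call an element of $\Gamma$ \emph{odd} if it
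reverses orientation. Take $E=\Pi^n$, $G=\Gamma^n\rtimes S_n$ and
$K=\{\pm1\}$. The spin cover $\tG$ is generated by $K$, by $S_n$, and by
$n$ copies $\{\rho_i\mid\rho\in\Gamma\}$ of $\Gamma$, with
$$\sigma\rho_i=\rho_{\sigma i}\sigma\quad(\sigma\in S_n),\qquad
\rho_i\rho'_j=\pm\rho'_j\rho_i\quad(i\ne j).$$
The sign is negative exactly when $\rho$ and $\rho'$ are both odd. We
write $s_{ij}$ for the transpositions, and $s_i=s_{i,i+1}$.

A \emph{cone point} is a point of $\Pi$ whose stabilizer is a nontrivial
group of rotations. Let $\A$ consist of the diagonals
$\{z_i=\rho z_j\}$, $i\neq j$, and of the axes $\{z_i=v\}$, where $v$ is
a cone point. Assign the polynomial
\begin{equation}\label{eq:quad}
t^2-\ep t-1
\end{equation}
to $(\{z_1=z_2\},o,s_1)$, where $o$ is the counterclockwise orientation.
For one cone point $v$ in each $\Gamma$-orbit, assign
$\prod_k(t-u_{v,k})$ to $(\{z_1=v\},o,\rho_1)$, where $\rho$ is the
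smallest counterclockwise rotation about $v$ in $\Gamma$. Let
$R=\Z[\ep][u_{v,k}^{\pm1}]$.

\begin{theorem}\label{th:plane}
These polynomials extend to a unique Hecke datum. The resulting algebra
$\HH_n(\Gamma)$ is a free $R$-module, with a basis of geodesics indexed
by $\Gamma^n\rtimes S_n$.
\end{theorem}

\begin{proof}
The axioms (b) and (c) determine the polynomials of all triples on the
chosen axes. We must check that they are invariant under the
stabilizers of these axes. The stabilizer of $\{z_1=v\}$ fixes
$(o,\rho_1)$. The stabilizer of $\{z_1=z_2\}$ is generated by $s_1$, by
elements acting on the other coordinates, and by the elements
$\rho_1\rho_2$. All of these fix $(o,s_1)$, except for $\rho_1\rho_2$ with
$\rho$ odd, which sends it to $(-o,-s_1)$. This replaces a meridian $T$
by $-T^{-1}$, and $-T^{-1}$ satisfies \eqref{eq:quad} when $T$ does. So
the datum exists. Sending $\ep$ to $0$ and the $u_{v,k}$ to roots of
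unity shows that it is a deformation.

Two axes meet in codimension three only if they are $\{z_i=\rho z_j\}$
and $\{z_i=\rho'z_j\}$, with $\rho^{-1}\rho'$ a reflection. So it suffices
to consider a point $p$ for which $\A_p$ consists of $\{z_1=z_2\}$ and
$\{z_1=rz_2\}$, where $r$ is a reflection. The group $G_p$ has order
four. It acts on the three-dimensional normal space by the half-turns
$s_1$, $s_1r_1r_2$ and $r_1r_2$ about three perpendicular lines. The
first two lines come from $\A_p$, and the third does not.

The unit sphere, minus the axes and modulo $G_p$, is thus a sphere with
two punctures and one orbifold point of order two. Its fundamental
group is $\Z*\Z/2\Z$. Taking the spin cover into account, the local
braid group is generated over $K$ by a meridian $T$ of the first axis
and an element $U$, subject only to $U^2=(r_1r_2)^2=-1$. The generators
can be chosen so that $TU$ is a meridian of the second axis. Therefore
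$\HH_p$ is defined by
$$T^2=\ep T+1,\qquad U^2=-1,\qquad (TU)^2=\pm\ep\,TU+1,$$
for one choice of sign. Given the first two relations, the third is
equivalent to $TU+UT-\ep U=\pm\ep$. Over the fraction field of $R$ this
is a Clifford algebra on the generators $T-\ep/2$ and $U$, so it has
dimension four. By Theorem~\ref{th:PBW}~(1), $\HH_p$ is spanned by four
elements, and hence it is free of rank four. Now apply
Theorem~\ref{th:PBW}~(2).
\end{proof}

\begin{remark}
\begin{enumerate}
\item Without the spin cover, an odd element of $\Gamma$ would make $T$
conjugate to $T^{-1}$, and \eqref{eq:quad} would force $2\ep=0$. This
explains the Clifford signs.
\item For $\Gamma=\Z^2\rtimes\Z/l\Z$ with $l=2,3,4,6$, the group $B$ is
the braid group of a punctured sphere, and $\HH_n(\Gamma)$ is the
generalized DaHa of \cite{EGO}. So these algebras are free over their
parameter rings for all $n$.
\end{enumerate}
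\end{remark}

\subsection{The elliptic DaHCa}
Let $n\ge2$. The affine Hecke-Clifford algebra of Jones-Nazarov
\cite{JN}, in the normalization of \cite{BK}, is generated over
$\Z[\ep]$ by $T_1,\ldots,T_{n-1}$, by commuting elements
$X_1^{\pm1},\ldots,X_n^{\pm1}$, and by odd elements $C_1,\ldots,C_n$. The
$T_i$ satisfy the braid relations, $T_i$ commutes with $C_j$ and $X_j$
for $j\ne i,i+1$, and
\begin{gather}
T_i^2=\ep T_i+1,\qquad T_iC_i=C_{i+1}T_i,\label{eq:TC}\\
C_i^2=1,\quad C_iX_i=X_i^{-1}C_i,\quad
C_iC_j=-C_jC_i,\quad C_iX_j=X_jC_i\quad(i\ne j),\label{eq:CX}\\
(T_i+\ep C_iC_{i+1})X_iT_i=X_{i+1}.\label{eq:TX}
\end{gather}
It is spanned by the monomials $X^aC^eT_w$, where $a\in\Z^n$,
$e\in\{0,1\}^n$ and $w\in S_n$. Put $C_i'=C_iX_i$. By \eqref{eq:TC} we
have $C_{i+1}T_i^{-1}C_i=T_i+\ep C_iC_{i+1}$, so \eqref{eq:TX} is
equivalent to
\begin{equation}\label{eq:TC'}
T_iC'_{i+1}=C'_iT_i.
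\end{equation}

\begin{definition}
The \emph{elliptic double affine Hecke-Clifford algebra} $\dahc$ is
obtained from the affine Hecke-Clifford algebra by adjoining commuting
even elements $Y_1^{\pm1},\ldots,Y_n^{\pm1}$, subject to
\begin{gather}
T_iY_{i+1}T_i=Y_i,\qquad T_iY_j=Y_jT_i\quad(j\ne i,i+1),\label{eq:TY}\\
C_1Y_j=Y_jC_1,\qquad C'_nY_j=Y_jC'_n\quad(1\le j\le n).\label{eq:CY}
\end{gather}
\end{definition}

For a Laurent polynomial $f$ in the $Y_j$ and for $i<k$, put
$$\Delta_{ik}f=\Delta_{ki}f=\frac{f-s_{ik}f}{1-Y_k/Y_i}.$$
The relations \eqref{eq:TY} give the Bernstein relation
\begin{equation}\label{eq:bern}
T_if=(s_if)T_i+\ep\,\Delta_{i,i+1}f.
\end{equation}

Write $\ii=\sqrt{-1}$. Let $\Gamma$ be the group of isometries of
$\Pi=\C$ generated by
$$r(z)=-\bar z,\qquad r'(z)=2-\bar z,\qquad\vartheta(z)=z-\ii.$$
The quotient $\C/\Gamma$ is an annulus bounded by two mirrors, and there
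are no cone points.

\begin{theorem}\label{th:dahc}
There is an isomorphism $\dahc\cong\HH_n(\Gamma)$. The monomials
$X^aC^eT_wY^b$, where $a,b\in\Z^n$, $e\in\{0,1\}^n$ and $w\in S_n$, form
a basis of $\dahc$ over $\Z[\ep]$.
\end{theorem}

\begin{proof}
The algebra $\dahc$ is generated by the $T_i$, the $Y_j^{\pm1}$, $C_1$
and $C_n'$. By \eqref{eq:CY} and \eqref{eq:bern}, the span of the
monomials is stable under right multiplication by these generators. So
the monomials span.

Take the base point $x$ with coordinates $z_j=j\delta(1+\ii)$, for a
small $\delta>0$. Send $C_j$, $C'_j$ and $Y_j$ to the braids
$([x,gx],g)$ with $g=r_j$, $r'_j$ and $\vartheta_j$. Send $T_i$ to the
counterclockwise half-turn of $z_i$ and $z_{i+1}$ about their midpoint,
paired with $s_i$. We check the relations.

The three convex sets
\begin{gather*}
\{0<\operatorname{Im}z_1<\cdots<\operatorname{Im}z_n<1\},\qquad
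\{|\operatorname{Re}z_1|<\operatorname{Re}z_2<\cdots<\operatorname{Re}z_n<1\},\\
\{0<\operatorname{Re}z_1<\cdots<\operatorname{Re}z_{n-1}
<1-|1-\operatorname{Re}z_n|\}
\end{gather*}
contain $x$ and lie in $E^\circ$. On the stabilizer of such a set in
$\tG$, the map $g\mapsto([x,gx],g)$ is a homomorphism. The first set is
stable under all $r_j$ and $r'_j$. This gives \eqref{eq:CX} and the
commutativity of the $X_j$. The second is stable under $r_1$ and all
$\vartheta_j$, and the third under $r'_n$ and all $\vartheta_j$. This
gives \eqref{eq:CY} and the commutativity of the $Y_j$.

The $T_i$ satisfy the braid relations and the quadratic relation.
During the half-turn $T_i$, the two moving points never have the same
real or imaginary part as a third point. So $T_i$ commutes with $C_j$,
$C'_j$ and $Y_j$ for $j\ne i,i+1$. When the two moving points have the
same imaginary part, $z_{i+1}$ lies to the left of $z_i$. Hence, at
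every moment of the half-turn, $z_{i+1}$ can move horizontally to its
image in the left mirror, and $z_i$ to its image in the right mirror.
Varying that moment gives the homotopies $T_iC_i=C_{i+1}T_i$ and
\eqref{eq:TC'}.

Along $T_iY_{i+1}T_i$ only $z_i$ and $z_{i+1}$ move, inside a vertical
strip containing no other point. The homotopy class of such a motion is
determined by the path of $z_{i+1}-z_i$ in $\C\setminus\ii\Z$. This
path starts at $\delta(1+\ii)$, crosses the imaginary axis just above
$0$, crosses back just below $\ii$, and ends at $\delta(1+\ii)+\ii$. It
is homotopic to the vertical segment, which is the path for $Y_i$. Thus
we have a homomorphism $\dahc\to\HH_n(\Gamma)$.

A path in general position crosses the mirrors one point at a time. The
$T_i$ and the $Y_j$ generate the braid group of the open annulus. The
configurations with exactly one point on a given boundary circle form a
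connected set, so every crossing is conjugate under this braid group to
$\pm C_1$ or $\pm C_n'$. Hence the homomorphism is surjective.

Finally, the monomials map to braids with distinct images in $G$. They
are therefore linearly independent in $\HH_n(\Gamma)$ modulo $\ep$. By
Theorem~\ref{th:plane}, $\ep$ is not a zero divisor in $\HH_n(\Gamma)$,
so they are linearly independent over $\Z[\ep]$. Both assertions
follow.
\end{proof}

\subsection{The trigonometric degeneration}
We now extend scalars to $\C$. Wang's trigonometric DaHCa
\cite[Definition~5.1]{W}, with its parameter $u$ regarded as a central
indeterminate, is generated over $\C[u]$ by
$\mathcal D=(\Cl_n\otimes\C[Y_1^{\pm1},\ldots,Y_n^{\pm1}])\rtimes S_n$
and by commuting elements $a_1,\ldots,a_n$. Here $\Cl_n$ is the Clifford
algebra on $c_1,\ldots,c_n$, and we write $a_i$ and $Y_i$ for his
$\epsilon_i^\vee$ and $e^{\epsilon_i}$. The element $a_j$ anticommutes
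with $c_j$, commutes with the other $c_i$, and commutes with $s_i$ for
$j\ne i,i+1$. The remaining relations are
\begin{align}
a_{i+1}s_i-s_ia_i&=u(1-c_{i+1}c_i),\label{eq:as}\\
[a_i,f]&=u\sum_{k\ne i}\operatorname{sgn}(k-i)\,(\Delta_{ik}f)\,
(1-c_ic_k)s_{ik}.\label{eq:af}
\end{align}
Let $I$ be the kernel of the homomorphism $\dahc\to\mathcal D$ given by
$\ep\mapsto0$, $X_i\mapsto1$, $T_i\mapsto s_i$, $C_i\mapsto c_i$ and
$Y_i\mapsto Y_i$.

\begin{theorem}
The graded algebra $\bigoplus_{k\ge0}I^k/I^{k+1}$ is Wang's trigonometric
DaHCa, with $u$ and $a_i$ the classes of $\ep$ and $X_i-1$.
\end{theorem}

\begin{proof}
Let $J$ be the ideal of $\C[\ep,X_1^{\pm1},\ldots,X_n^{\pm1}]$ generated
by $\ep$ and the $X_i-1$. By Theorem~\ref{th:dahc}, $I=J\dahc$. As $I$ is
two-sided, $I^k=J^k\dahc$. So the graded algebra is
$\C[u,a_1,\ldots,a_n]\otimes\mathcal D$ as a vector space. Wang's algebra
is spanned by the same monomials, and it remains to check his
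relations.

All of them except \eqref{eq:af} are leading terms of relations of the
affine Hecke-Clifford algebra. For instance, \eqref{eq:as} comes from
\eqref{eq:TX} in the form
$(T_i+\ep C_iC_{i+1})X_i=X_{i+1}(T_i-\ep)$.

Put $S=T_{n-1}\cdots T_1$ and $w=s_{n-1}\cdots s_1$. By \eqref{eq:bern},
$$S\,(w^{-1}f)\,S^{-1}\equiv f-\ep\sum_{k<n}(\Delta_{kn}f)\,s_{kn}
\pmod{\ep I}.$$
The left side commutes with $C_n=SC_1S^{-1}$. Hence
$$[C_n,f]\equiv\ep\sum_{k<n}(\Delta_{kn}f)(c_n-c_k)s_{kn}\pmod{\ep I}.$$
On the other hand, $C_n[X_n,f]=-[C_n,f]X_n$ by \eqref{eq:CY}. This
proves \eqref{eq:af} for $i=n$. The other cases follow by descending
induction on $i$, using $a_i=s_ia_{i+1}s_i-u(1-c_ic_{i+1})s_i$ and the
identity $1-(1-Y_i/Y_{i+1})^{-1}=(1-Y_{i+1}/Y_i)^{-1}$.
\end{proof}

\begin{remark}
The $C_i$ generate a copy of $\Cl_n$, which is a central simple
superalgebra. Hence $\dahc\cong\Cl_n\otimes\ddot\HH^-$, where
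$\ddot\HH^-$ is the supercentralizer of $\Cl_n$. In view of the
corresponding isomorphisms in \cite{W}, the algebra $\ddot\HH^-$ is the
elliptic DaHa of the spin symmetric group.
\end{remark}

\section{The symmetrizing trace}\label{sec:trace}

\subsection{The conjecture of Brou\'e-Malle-Michel}
Let $G\neq1$ be a finite group generated by complex reflections of a
Hermitian space $E$, with $E^G=0$. Let $\A$ be the set of reflecting
hyperplanes, and take $R=\Z[u_{H,k}^{\pm1}]$ as in
Corollary~\ref{cor:complex}. By Steinberg's theorem, $G_p$ is the full
stabilizer of $p$. So $G$ acts freely on $E^\circ$, the group $B$ is
the braid group of $G$, and $\HH$ is the generic Hecke algebra of
\cite{BMR}. Let $\bpi\in B$ be the central loop
$t\mapsto e^{2\pi\ii t}x$, and let $*$ be the automorphism of $R$ which
inverts all the $u_{H,k}$.

\begin{theorem}\label{th:trace}
There is an $R$-linear map $\tau:\HH\to R$ with the following
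properties.
\begin{enumerate}
\item The bilinear form $\tau(ab)$ is symmetric, and it induces an
isomorphism $\HH\cong\operatorname{Hom}_R(\HH,R)$.
\item There are lifts $T_g\in B$ of the elements $g\in G$, with $T_1=1$,
which form a basis of $\HH$ and satisfy $\tau(T_g)=\delta_{g,1}$. In
particular, $\tau$ specializes to the canonical trace of the group
algebra.
\item The element $\tau(\bpi)$ is a unit, and
$\tau(b^{-1})^*=\tau(b\bpi)/\tau(\bpi)$ for all $b\in B$.
\item For every $p\ne0$, the algebra $\HH$ is a free left module over the
parabolic subalgebra $\HH_p$, and $\tau$ restricts to the corresponding
trace of $\HH_p$.
\end{enumerate}
\end{theorem}

Parts (1) and (3), with the last sentence of (2), constitute the
conjecture in \cite[\S2]{BMM}, where it is shown that these properties
determine $\tau$. The first sentence of (2) is the lifting conjecture
of \cite{MaMi}.

\subsection{The braids between antipodal points}
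Define the \emph{angle} of a braid to be the length of its radial
projection to the unit sphere. The cone over a path can be unrolled
into the plane without changing lengths. This shows that, for
$|x|=|y|$, a braid from $x$ to $y$ of length less than $2|x|$ has angle
less than $\pi$. Conversely, a braid of angle less than $\pi$ is
homotopic within its cone to one of length less than $2|x|$.

Let $F_x\subset\HH(x,-x)$ be the span of the braids of length less than
$2|x|$, or equivalently of angle less than $\pi$. For $b=(\gamma,g)$,
write $b^-=(-\gamma,g)$. Since $-1$ is complex linear and preserves each
hyperplane, $b\mapsto b^-$ respects the Hecke relations.

\begin{lemma}\label{lem:top}
\begin{enumerate}
\item For any braid $b$ from $x$ to $x'$, we have
$b^{-1}F_x\,b^-=F_{x'}$.
\item The module $F_x$ has a basis of braids, one over each $g\ne1$. Any
half great circle from $x$ to $-x$ which lies in $E^\circ$ completes it
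to a basis of $\HH(x,-x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $gx\ne x$ for $g\ne1$, we can choose $\eta>0$ such that
$|x+gx|\le2|x|-10\eta$ for all $g\ne1$, and such that the ball of radius
$\eta$ about $x$ lies in $E^\circ$. Let $|x'-x|<\eta$ and $|y+x|<\eta$.
Then
$$d(x',gy)<2|x|-8\eta\quad(g\ne1),\qquad d(x',y)>2|x|-2\eta.$$
By Theorem~\ref{th:straight}, the span of the braids from $x'$ to $y$ of
length less than $L$ is the same for all $L$ with
$2|x|-8\eta\le L\le d(x',y)$. Denote it by $F(x',y)$.

Moving $x'$ and $y$ along segments inside their balls adds less than
$4\eta$ to the length of a braid. So the resulting identifications
between the modules $\HH(x',y)$ preserve the submodules $F(x',y)$. As
$F(x',-x')=F_{x'}$, this proves (1) for short paths, and hence for all
paths. For a braid with constant path, (1) holds because $G$ preserves
lengths. These two cases give (1) in general.

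Now take $x'=x$ and $y$ generic. By Theorem~\ref{th:PBW}, the $b_g$ with
$g\ne1$ form a basis of $F(x,y)$, and the chord $b_1=[x,y]$ completes it
to a basis of $\HH(x,y)$. Given a half great circle in $E^\circ$, take a
point $y_0\neq-x$ on it within $\eta$ of $-x$. The arc from $x$ to $y_0$
is homotopic to the chord, because $E^\circ$ is a cone. Choosing the
generic point $y$ close to $y_0$ proves (2).
\end{proof}

\subsection{The construction of the trace}
The half circle $h_x(t)=e^{-\pi\ii t}x$, $0\le t\le1$, lies in
$E^\circ$. For any braid $b$ from $x$ to $x'$, multiplication by the
scalars $e^{-\pi\ii t}$ gives a homotopy
\begin{equation}\label{eq:central}
b\,h_{x'}=h_x\,b^-.
\end{equation}
By Lemma~\ref{lem:top}~(2), we can define $\tau$ by
$$a\,h_x\equiv\tau(a)\,h_x\pmod{F_x}\qquad(a\in\HH).$$

\begin{proof}[Proof of Theorem~\ref{th:trace}]
(1) Let $b\in B$. The map $v\mapsto b^{-1}vb^-$ preserves $F_x$. By
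\eqref{eq:central}, it fixes $h_x$ and sends $ah_x$ to $b^{-1}ab\,h_x$.
Hence $\tau(b^{-1}ab)=\tau(a)$, and $\tau$ is a trace.

Choose $y$ so that $(x,y)$ and $(y,-x)$ are generic, and so that the
angles $\theta_g$ between $x$ and $gy$ are distinct. By
Theorem~\ref{th:PBW}, the braids
$$b_g=([x,gy],g),\qquad b'_g=([y,-g^{-1}x],g^{-1})$$
form bases of $\HH(x,y)$ and $\HH(y,-x)$. The product $b_gb'_{g'}$ has
angle $\theta_g+\pi-\theta_{g'}$. It therefore lies in $F_x$ when
$\theta_g<\theta_{g'}$. When $g=g'$, it is homotopic to the half great
circle through the direction of $gy$, so it generates
$\HH(x,-x)/F_x$. Thus the pairing
$$\HH(x,y)\times\HH(y,-x)\longrightarrow\HH(x,-x)/F_x=R\,h_x$$
has a triangular matrix with units on the diagonal. If $\gamma$ is a
path from $x$ to $y$, the value of this pairing on
$(a\gamma,\gamma^{-1}bh_x)$ is $\tau(ab)h_x$. This proves (1).

(2) Multiply the basis of Lemma~\ref{lem:top}~(2), completed by $h_x$,
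on the right by $h_x^{-1}$.

(3) The $*$-semilinear map $\iota(b)=(b^-)^{-1}$ reverses products. It
respects the Hecke relations, since $\prod_k(T^{-1}-u_{H,k}^{-1})$ is an
invertible multiple of $\prod_k(T-u_{H,k})$. It preserves $\HH(x,-x)$ and
preserves lengths, so it preserves $F_x$. The braid $\iota(h_x)$ is the
half circle $t\mapsto e^{\pi\ii t}x$, which equals $\bpi h_x$. By
Lemma~\ref{lem:top}~(2), $\tau(\bpi)$ is a unit. For $b\in B$, we have
$\iota(b^{-1}h_x)=\bpi h_xb^-=b\bpi h_x$ by \eqref{eq:central}. Applying
$\iota$ to the congruence which defines $\tau(b^{-1})$ now gives
$\tau(b\bpi)=\tau(b^{-1})^*\tau(\bpi)$.

(4) By Lemma~\ref{lem:top}~(1) and \eqref{eq:central}, $\tau$ is
compatible with change of base point. So we may choose $x$ as we wish.

Choose $y\in E^\circ$ so that the segments $[p,gy]$ meet no hyperplane
outside $\A_p$. A thin neighborhood $U$ of their union satisfies the
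hypotheses of Lemma~\ref{lem:local}. Take $x$ close to $p$, with $(x,y)$
generic. We obtain a homomorphism of left $\HH_p$-modules
$$\bigoplus_{g\in G_p\backslash G}\HH_p(x,gy)\longrightarrow\HH(x,y).$$
It sends the geodesic bases of the summands bijectively onto the
geodesic basis of the target, so it is an isomorphism. Each summand is
free of rank one over $\HH_p$.

For the last assertion we may assume $G_p\neq1$. Let $E'$ be the
orthogonal complement of the fixed space of $G_p$, and let $x'\in E'$ be
a unit vector off the hyperplanes in $\A_p$. Take $x=p+\delta x'$, with
$\delta$ so small that the set
$$\Omega=\{e^{-\pi\ii t}p+v\mid0\le t\le1,\ v\in E',\ |v|\le\delta\}$$
meets no hyperplane outside $\A_p$. Let $T_w$, $w\ne1$, belong to the
basis of $\HH_p$ given by (2) for the action of $G_p$ on $E'$. Then
$T_wh_{x'}$ is represented by a path $\beta$ on the unit sphere of $E'$,
parametrized by $[0,1]$ with constant speed $\theta<\pi$. The set
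$\Omega\cap E^\circ$ is the product of an arc with the complement of the
hyperplanes in a ball of $E'$. Hence $T_wh_x$ is represented by
$t\mapsto e^{-\pi\ii t}p+\delta\beta(t)$. This path lies on the sphere of
radius $|x|$, and its length is
$(\pi^2|p|^2+\theta^2\delta^2)^{1/2}<\pi|x|$. So $T_wh_x\in F_x$, and
$\tau(T_w)=0$. Since $\tau(1)=1$, the two traces agree on $\HH_p$.
\end{proof}

\begin{thebibliography}{BCCK}

\bibitem[AB]{AB} D.~Allcock and T.~Basak,
{\em Geometric generators for braid-like groups},
Geom. Topol. {\bf 20} (2016), 747--778.

\bibitem[BCCK]{BCCK} C.~Boura, E.~Chavli, M.~Chlouveraki and K.~Karvounis,
{\em The BMM symmetrising trace conjecture for groups $G_4$, $G_5$, $G_6$,
$G_7$, $G_8$}, J. Symbolic Comput. {\bf 96} (2020), 62--84.

\bibitem[BMM]{BMM} M.~Brou\'e, G.~Malle and J.~Michel,
{\em Towards spetses I}, Transform. Groups {\bf 4} (1999), 157--218.

\bibitem[BMR]{BMR} M.~Brou\'e, G.~Malle and R.~Rouquier,
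{\em Complex reflection groups, braid groups, Hecke algebras},
J. Reine Angew. Math. {\bf 500} (1998), 127--190.

\bibitem[BK]{BK} J.~Brundan and A.~Kleshchev,
{\em Hecke-Clifford superalgebras, crystals of type $A_{2\ell}^{(2)}$ and
modular branching rules for $\widehat S_n$},
Represent. Theory {\bf 5} (2001), 317--403.

\bibitem[CC]{CC} E.~Chavli and M.~Chlouveraki,
{\em The freeness and trace conjectures for parabolic Hecke subalgebras},
J. Pure Appl. Algebra {\bf 226} (2022).

\bibitem[Ch]{Ch} I.~Cherednik, {\em Double affine Hecke algebras},
London Math. Soc. Lecture Note Series {\bf 319}, Cambridge University
Press, 2005.

\bibitem[E1]{E1} P.~Etingof,
{\em Cherednik and Hecke algebras of varieties with a finite group action},
Mosc. Math. J. {\bf 17} (2017), 635--666.

\bibitem[E2]{E2} P.~Etingof,
{\em Proof of the Brou\'e-Malle-Rouquier conjecture in characteristic zero
(after I.~Losev and I.~Marin--G.~Pfeiffer)},
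Arnold Math. J. {\bf 3} (2017), 445--449.

\bibitem[EGO]{EGO} P.~Etingof, W.~L.~Gan and A.~Oblomkov,
{\em Generalized double affine Hecke algebras of higher rank},
J. Reine Angew. Math. {\bf 600} (2006), 177--201.

\bibitem[EOR]{EOR} P.~Etingof, A.~Oblomkov and E.~Rains,
{\em Generalized double affine Hecke algebras of rank 1 and quantized
del Pezzo surfaces}, Adv. Math. {\bf 212} (2007), 749--796.

\bibitem[ER]{ER} P.~Etingof and E.~Rains,
{\em New deformations of group algebras of Coxeter groups},
Int. Math. Res. Not. (2005), 635--646.

\bibitem[Gr]{Gr} M.~Grinberg,
{\em A generalization of Springer theory using nearby cycles},
Represent. Theory {\bf 2} (1998), 410--431.

\bibitem[HKTY]{HKTY} K.~Honda, R.~Krutowski, Y.~Tian and T.~Yuan,
{\em Morse theory of loop spaces and Hecke algebras}, preprint, 2025.

\bibitem[HTY]{HTY} K.~Honda, Y.~Tian and T.~Yuan,
{\em Higher-dimensional Heegaard Floer homology and Hecke algebras},
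preprint, 2022.

\bibitem[JN]{JN} A.~Jones and M.~Nazarov,
{\em Affine Sergeev algebra and $q$-analogues of the Young symmetrizers for
projective representations of the symmetric group},
Proc. London Math. Soc. {\bf 78} (1999), 481--512.

\bibitem[KW]{KW} T.~Khongsap and W.~Wang,
{\em Hecke-Clifford algebras and spin Hecke algebras II: the rational double
affine type}, Pacific J. Math. {\bf 238} (2008), 73--103.

\bibitem[MM]{MM} G.~Malle and A.~Mathas,
{\em Symmetric cyclotomic Hecke algebras},
J. Algebra {\bf 205} (1998), 275--293.

\bibitem[MaMi]{MaMi} G.~Malle and J.~Michel,
{\em Constructing representations of Hecke algebras for complex reflection
groups}, LMS J. Comput. Math. {\bf 13} (2010), 426--450.

\bibitem[Ol]{Ol} G.~Olshanski,
{\em Quantized universal enveloping superalgebra of type $Q$ and a
super-extension of the Hecke algebra},
Lett. Math. Phys. {\bf 24} (1992), 93--102.

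\bibitem[Ts]{Ts} S.~Tsuchioka,
{\em BMR freeness for icosahedral family},
Exp. Math. {\bf 29} (2020), 234--245.

\bibitem[W]{W} W.~Wang,
{\em Double affine Hecke algebras for the spin symmetric group},
Math. Res. Lett. {\bf 16} (2009), 1071--1085; arXiv:math/0608074.

\end{thebibliography}

\end{document}
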